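\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\tri}{tri}

\title{Spectral-Norm Low-Rank Approximation in\\ One Pass and Nearly Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study low-rank approximation in the spectral norm when the rows of an $n\times d$ matrix arrive in an arbitrary order. Price and Xun (FOCS 2024) showed that $\tO(d)$ space suffices to find the top singular vector under a polylogarithmic spectral gap. Their work leaves open whether a comparable guarantee holds for rank $k>1$, and whether a constant gap already suffices for constant accuracy. We settle both questions.

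We first give a one-pass algorithm that computes an $O(\log d)$-approximate rank $k$ projection in $\tO(dk)$ words, for every $k$ and with no gap assumption. The earlier bounds known to us for $k>1$ lose a power of $d/k$. The algorithm grows a subspace online, guided by a test on powers of the triangular part of a Gram matrix. We bound the dimension of this subspace by a sum of online ridge leverage scores, following Braverman et al.\ (FOCS 2020), and we obtain the same guarantee in the sliding window model.

We then show that every $q$-pass $\alpha$-approximation needs $d^2\exp(-O(q\alpha^2\log 2\alpha))$ bits, already for $k=1$. Hence the best one-pass approximation factor in nearly linear space is $(\log d)^{\Theta(1)}$. Moreover, a constant factor in space $d^{2-\Omega(1)}$ requires $\Omega(\log d)$ passes, which matches the power method.
\end{abstract}

\section{Introduction}
Large data matrices are often produced one row at a time and are never stored in full. A sensor array with $d$ channels, for example, reports one vector of readings at each time step, and an analyst wants the few directions that explain most of the activity. This is the \emph{row-arrival model} of streaming. The covariance matrix determines these directions but takes $d^2$ words, whereas $k$ directions take only $dk$.

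If error is measured in the Frobenius norm, then space close to $dk$ is known to suffice, through Frequent Directions~\cite{GLPW16} or through sampling by online ridge leverage scores~\cite{BDM20}. However, such a guarantee says little when noise is spread over many channels. If the signal has variance $\sqrt d$ and each of the other directions has variance $1$, then a subspace that misses the signal entirely is still nearly optimal. The spectral norm does detect this failure. Subspace iteration achieves a constant factor in that norm with $O(\log d)$ passes~\cite{HMT11}, but in one pass and $O(dk)$ space, Frequent Directions guarantees only a factor $O(\sqrt{d/k})$.

Price and Xun~\cite{PX24} showed that a polynomial loss is unavoidable for mergeable summaries, which include linear sketches. They also showed that it is avoidable for $k=1$ in a stream: a variant of Oja's algorithm~\cite{Oja82} finds the top singular vector in $\tO(d)$ space once $\sigma_1^2/\sigma_2^2=\Omega(\log n\log d)$. Kacham and Woodruff~\cite{KW24} lowered this requirement to $\Omega(\log^2d)$. That approach tunes a learning rate to a single singular value, while the top $k$ singular values can lie at unrelated scales. Can one pass handle every $k$? And is the logarithmic gap a feature of the problem, or only of the algorithm?

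We consider two formulations. In both, the rows of $A\in\RR^{n\times d}$ have norm at most $1$, and the singular values of $A$ are $\sigma_1\ge\sigma_2\ge\cdots$.

\paragraph{Spectral-Norm Low-Rank Approximation.}
Given a rank $1\le k<d$ and a precision $\gamma\in(0,1]$, let $\bar\sigma=\max(\sigma_{k+1},\gamma)$. An \emph{$\alpha$-approximation} is a rank $k$ orthogonal projection $P$ with $\norm{A-AP}\le\alpha\bar\sigma$. The optimal error is $\sigma_{k+1}$. Our space bounds are polylogarithmic in $1/\gamma$.

\paragraph{Principal Component Analysis.}
Here the goal is a subspace that makes a small angle with the span of the top $k$ right singular vectors. If these are the columns of $V$, then
\begin{equation}\label{eq:angle}
\sigma_k\norm{V^\top(I-P)}\le\norm{A-AP}.
\end{equation}
So for an $\alpha$-approximation, every principal angle has sine at most $\alpha\bar\sigma/\sigma_k$.

\subsection{Our Contributions}
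We answer both questions above, by an algorithm for all ranks and a lower bound for all algorithms.

\paragraph{Algorithms for Every Rank.}
Our main result replaces the polynomial approximation factor by a logarithmic one.

\begin{theorem}[One-Pass Spectral-Norm Low-Rank Approximation]
There is a randomized one-pass algorithm that uses $\tO(dk)$ words and $\tO(dk)$ time per row, and with high probability outputs an $O(\log d)$-approximation. It also estimates every singular value to additive error $O(\log d)\,\bar\sigma$. (See Theorem~\ref{thm:stream}.)
\end{theorem}

By \eqref{eq:angle}, a gap $\sigma_k^2/\bar\sigma^2=\Omega(\log^2d)$ suffices to recover the top $k$ singular space to constant accuracy. This is the gap that~\cite{PX24,KW24} require for $k=1$, although their error bound in that case is sharper than ours. The theorem also estimates $\norm A$ within a factor $O(\log d)$ in $\tO(d)$ words. By comparison, a linear sketch needs dimension $\Omega(d^2/\alpha^4)$ for a factor $\alpha$~\cite{LW16}.

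Although our summary cannot be made mergeable, it can handle the expiration of old rows.

\begin{theorem}[Sliding Window Spectral-Norm Low-Rank Approximation]
There is a randomized algorithm that uses $\tO(dk)$ words and, given a window length at query time, with high probability outputs an $O(\log d)$-approximation for the matrix of rows in the window. (See Theorem~\ref{thm:window}.)
\end{theorem}

\paragraph{Lower Bounds for One or More Passes.}
We next show that some logarithmic loss is necessary.

\begin{theorem}[Space, Passes, and Approximation]
For $k=1$, every randomized $q$-pass $\alpha$-approximation algorithm uses at least $d^2\exp(-O(q\alpha^2\log2\alpha))$ bits. The same holds for finding a vector of squared correlation $1/2$ with the top singular vector under the promise $\sigma_1\ge\alpha\sigma_2$. (See Theorem~\ref{thm:lower}.)
\end{theorem}

In space $d^{2-\Omega(1)}$, one pass therefore forces $\alpha^2=\Omega(\log d/\log\log d)$, and constant $\alpha$ forces $\Omega(\log d)$ passes. The one-pass lower bound of~\cite{PX24} excludes error $o(1)$ at constant gap, but allows constant error at a large constant gap. A barrier at gap $\log d/\log\log d$ was known for Oja's algorithm with a fixed learning rate~\cite{KW24}. Logarithmic or nearly logarithmic bounds on the number of rounds were known for matrix-vector queries~\cite{SER18} and for linear measurements~\cite{KW23}. Our bound restricts only the memory. Figure~\ref{fig:results} collects these results.

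\begin{figure}[ht]
\centering\small
\begin{tabular}{|l|c|c|l|}\hline
Setting & Factor, or gap $\sigma_k/\sigma_{k+1}$ & Space & Reference\\\hline\hline
One pass, any $k$ & $O(\sqrt{d/k})$ & $O(dk)$ & \cite{GLPW16}\\\hline
One pass, $k=1$ & $O(\log d)$ & $\tO(d)$ & \cite{PX24,KW24}\\\hline
One pass, any $k$ & $O(\log d)$ & $\tO(dk)$ & Theorem~\ref{thm:stream}\\\hline
Sliding window, any $k$ & $O(\log d)$ & $\tO(dk)$ & Theorem~\ref{thm:window}\\\hline\hline
Mergeable summaries & $\widetilde\Omega(d^{1/4})$ & $\tO(d)$ & \cite{PX24}\\\hline
One pass & $\Omega(\sqrt{\log d/\log\log d})$ & $d^{2-\Omega(1)}$ & Theorem~\ref{thm:lower}\\\hline
$o(\log d)$ passes & $\omega(1)$ & $d^{2-\Omega(1)}$ & Theorem~\ref{thm:lower}\\\hline
\end{tabular}
\caption{Upper bounds (top) and lower bounds for $k=1$ (bottom), for rows in arbitrary order.}
\label{fig:results}
\end{figure}

\subsection{Overview of Our Techniques}
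Our starting point is the approach of Braverman et al.~\cite{BDM20} to the Frobenius norm. They measure each row against its predecessors by the online ridge leverage score of~\cite{CMP16}, and they use a determinant to show that these scores sum to $\tO(k)$. They then use correctness on all prefixes to handle sliding windows. Their regularizer is the Frobenius tail divided by $k$. With the regularizer $\sigma_{k+1}^2$ that we need, the sum can be $\Omega(d)$, as the identity matrix shows. We therefore apply the scores to the projections of the rows onto the top $k$ singular space. The algorithm never sees these projections, so the scores appear only in the analysis.

\paragraph{Growing a Subspace Online.}
Suppose that $\sigma_{k+1}\le1$. As in the online PCA algorithm of Karnin and Liberty~\cite{KL15}, we project each row onto a growing subspace $W$, and we enlarge $W$ to keep the matrix $B$ of residuals small. The difficulty is to notice that $\norm B$ is growing without storing $B^\top B$.

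\paragraph{A Power Method in One Pass.}
Each multiplication by $BB^\top$ costs a new pass. Its strictly lower triangular part $N$ is different, since row $t$ of $N$ involves only the first $t$ residuals. We can thus apply all of $N,N^2,\ldots,N^J$ to a random vector in one pass, storing $J$ vectors in $\RR^d$. Such powers appear in the moment estimators of Kong and Valiant~\cite{KV17}, and they give the coefficients of Oja's iteration as a polynomial in the learning rate. One may worry that cancellations keep them small while $\norm B$ is large. We exclude this by letting the learning rate be complex and applying the maximum principle, in the spirit of the trace inequalities of~\cite{SBT17}.

\paragraph{Bounding the Dimension.}
When a stored vector has a large component outside $W$, we add it to $W$ and continue with fresh randomness, using the sketch switching method of~\cite{BJWY20}. A volume argument shows that many additions force many large singular values of $N$. The tail of $A$ contributes few of them, by classical bounds on triangular truncation. The head of $A$ contributes a matrix whose squared Frobenius norm is bounded by the sum of the online scores, up to logarithmic factors. Thus $\dim W=\tO(k)$.

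\paragraph{Hiding a Vector in Random Subspaces.}
As in~\cite{PX24}, our lower bound plants a common vector in the inputs of $p$ players. We give each player a random subspace of dimension about $d/p$ through that vector; random subspaces were used for quadratic space bounds in~\cite{DKS19}. An inequality on sections of sets in $\RR^d$ shows that one message multiplies the information about the vector by only $O(p)$, apart from a small additive term.

\subsection{Organization and Open Questions}
Section~\ref{sec:online} gives the online algorithm for a fixed error scale. Section~\ref{sec:models} derives the streaming and sliding window algorithms, and Section~\ref{sec:lower} proves the lower bound.

Our results do not determine the exponent of $\log d$ in the best one-pass factor, which lies between $1/2$ and $1$. We lose one factor $\sqrt{\log d}$ to the number of powers and another to triangular truncation. Is the second loss necessary? It would also be interesting to find the best factor for $q$ passes when $1<q=o(\log d)$.

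\subsection{Preliminaries}
We write rows as column vectors $a_1,a_2,\ldots$, and $A_t$ is the matrix of the first $t$ rows. The stream is fixed in advance, and $n$ is a known bound on its length. Let $L=\log_2(nd/\gamma)$. The notation $\tO$ hides powers of $L$, and high probability means $1-(nd)^{-c}$ for any desired constant $c$. Our algorithms use exact arithmetic, and a word holds one real number; we do not analyze rounding. The lower bound counts bits.

The spectral, Frobenius, and Schatten $p$ norms are $\norm\cdot$, $\norm\cdot_F$, and $\norm\cdot_p$. We use Weyl's inequality $\sigma_{i+j-1}(X+Y)\le\sigma_i(X)+\sigma_j(Y)$ freely. A \emph{staircase truncation} $T(X)$ keeps the entries $(t,s)$ of $X$ with $s\le m_t$ and zeroes the rest, where $m_1\le m_2\le\cdots$. The case $m_t=t-1$ is denoted $\tri(X)$. The following theorem is usually stated for triangular truncation, and the staircase form follows by inserting zero rows and columns.

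\begin{theorem}[Triangular Truncation]\cite{GK70,Dav88}\label{thm:tri}
There is a constant $C_0\ge1$ such that $\norm{T(X)}_p\le C_0\,p\norm X_p$ for every staircase truncation $T$, matrix $X$, and $2\le p<\infty$.
\end{theorem}

For $d\ge4$, taking $p=\log_2d$ gives
\begin{equation}\label{eq:tri}
\norm{T(X)}\le2C_0\log_2d\cdot\norm X\qquad\text{whenever }\operatorname{rank}(X)\le d.
\end{equation}

\section{An Online Algorithm for a Fixed Error Scale}\label{sec:online}
In this section, we are given a guess $\Delta\ge\gamma$ for $\bar\sigma$. We divide all rows by $\Delta$, so that the guess becomes $1$ and the rows have norm at most $1/\gamma$. Our parameters are
\[
J=\lceil9\log_2d\rceil,\qquad\rho=48C_0^2J,\qquad R=44\rho J,\qquad\theta=d^8,\qquad r_{\max}=\lceil CkLJ^5\rceil,
\]
where $C$ is a sufficiently large constant. Note that $R\le\rho^2=O(\log^2d)$.

We assume that $d>r_{\max}$, which implies $d\ge R+4$ and $d\ge CL$. Otherwise $d=\tO(k)$, and we simply take $W=\RR^d$, output each row unchanged, and never report overflow.

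\subsection{Certifying a Small Spectral Norm}
We first show that the powers of the triangular part of a Gram matrix control the whole matrix.

\begin{lemma}[Triangular Power Test]\label{lem:power}
Let the rows $b_1,\ldots,b_t$ of $B$ have norm at most $2$, and let $N=\tri(BB^\top)$. If $\norm{N^j}\le2^J\rho^j$ for all $1\le j\le J$, then $\norm B^2\le R$.
\end{lemma}
\begin{proof}
Since $\norm{N^J}\le(2\rho)^J$, dividing $j$ by $J$ with remainder gives $\norm{N^j}\le2^J(2\rho)^j$ for every $j\ge0$. For complex $w$ with $|w|\ge4\rho$, summing a geometric series then gives $\norm{(wI-N)^{-1}}\le2^J/\rho$.

Consider the ordered product
\[
M(w)=\Big(I+\frac{b_tb_t^\top}{w}\Big)\cdots\Big(I+\frac{b_1b_1^\top}{w}\Big)
=I+\sum_{j\ge1}\frac{B^\top N^{j-1}B}{w^j}=I+B^\top(wI-N)^{-1}B.
\]
Its $s$-th factor is normal, with eigenvalues $1$ and $1+\norm{b_s}^2/w$. If $\operatorname{Re}w=-2$, then $\big|w+\norm{b_s}^2\big|\le|w|$ because $\norm{b_s}^2\le4$. Hence $\norm{M(w)}\le1$ on this line.

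Let $u$ be a real unit vector with $\norm{Bu}=\norm B$, and let $x=\norm B^2/\rho$. Define $f(z)=u^\top M(1/z-2)\,u$. This is a polynomial in $z/(1-2z)$, so it is analytic on the disc $|z|\le1/(6\rho)$, with $f(0)=1$ and $f'(0)=\norm B^2$. On this disc $|1/z-2|\ge4\rho$, so $|f|\le\Lambda:=1+2^Jx$. On its imaginary diameter $\operatorname{Re}(1/z-2)=-2$, so $|f|\le1$.

The function $\frac4\pi\operatorname{Re}\arctan(6\rho z)$ is bounded and harmonic on the right half of the disc. It equals $0$ on the open diameter and $1$ on the open arc. The maximum principle for the subharmonic function $\ln|f|$ (the two-constants theorem) thus gives
\[
\ln|f(z)|\le\frac4\pi\arctan(6\rho z)\ln\Lambda\qquad\text{for real }0<z<\frac1{6\rho}.
\]
Dividing by $z$ and letting $z\to0$ yields $x\le8\ln\Lambda\le8J\ln2+8\ln(1+x)$. Since $\ln(1+x)\le2+x/16$, we conclude that $x\le12J+32\le44J$.
\end{proof}

\subsection{Bounding the Residual}
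Algorithm~\ref{alg:online} applies this test to its own residuals. A \emph{probe} is a list of vectors $y_1,\ldots,y_J\in\RR^d$ driven by its own Gaussian inputs. The probes form groups. Every group is updated from the start of the stream, but only the current group influences $W$. We write $P_W$ for the orthogonal projection onto $W$, and we store $W$ as an orthonormal basis to which vectors are only appended.

\begin{algorithm}[ht]
\caption{Online spectral-norm approximation at scale $1$}\label{alg:online}
\begin{algorithmic}[1]
\Require Rows $a_1,a_2,\ldots\in\RR^d$ and a rank $k$.
\Ensure A vector $\hat a_t\in W$ for each row, until overflow.
\State $W\gets\{0\}$, $i\gets1$
\State Create $r_{\max}+1$ groups of $g=\lceil CL\rceil$ probes, with all vectors zero.
\For{each row $a_t$}
\If{$\norm{(I-P_W)a_t}>2$} add $a_t$ to $W$. \Comment{Heavy row}
\EndIf
\State $P_t\gets P_W$, $b_t\gets(I-P_t)a_t$, and output $\hat a_t=P_ta_t$.
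\For{each probe $(y_1,\ldots,y_J)$ of each group}
\For{$j=J$ down to $2$} $y_j\gets y_j+\ip{b_t}{y_{j-1}}\,b_t/\rho$
\EndFor
\State $y_1\gets y_1+\xi_tb_t$, for a fresh standard Gaussian $\xi_t$.
\EndFor
\While{$\dim W\le r_{\max}$ and a probe of group $i$ has $\norm{(I-P_W)y_j}>\theta$ for some $j$}
\State Pick one such probe and $j$. \Comment{Alarm at level $j$}
\State Add all of its vectors $y_1,\ldots,y_J$ to $W$, and set $i\gets i+1$.
\EndWhile
\If{$\dim W>r_{\max}$} report overflow and halt.
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

Each alarm increases $\dim W$, so the algorithm never runs out of groups. Let $B_t$ have rows $b_1,\ldots,b_t$, each of norm at most $2$, and define
\[
N_t=\tri(B_tB_t^\top),\qquad S_t=N_t/\rho,\qquad Y_{j,t}=B_t^\top S_t^{j-1}.
\]
By induction on $j$, a probe with inputs $\xi\in\RR^t$ holds $y_j=Y_{j,t}\,\xi$ after row $t$. Also, for $s\le t$,
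\begin{equation}\label{eq:row}
\text{row $s$ of $S_t^j$ equals $b_s^\top Y_{j,s-1}/\rho$, padded with zeros.}
\end{equation}
We next show that the probes measure these operators correctly, even though $W$ depends on earlier alarms.

\begin{lemma}[Accuracy of the Probes]\label{lem:probes}
With high probability, the following hold for all $j\le J$ whenever a group is tested after a row $t$.
\begin{enumerate}
\item Some probe of the group has $\norm{(I-P_W)y_j}\ge\frac12\norm{(I-P_W)Y_{j,t}}$.
\item Every probe of the group has $\norm{y_j}\le d\norm{Y_{j,t}}_F$ and $\norm{N_t\xi}\le d\norm{N_t}_F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i$ and condition on the inputs of groups $1,\ldots,i-1$. Consider the execution in which alarms are disabled once group $i$ becomes current. Its subspaces and residuals are now fixed, and they agree with the true execution at every test of group $i$.

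For a fixed matrix $Z$ and a standard Gaussian vector $\xi$, projecting on the top singular vector shows that $\norm{Z\xi}\ge\norm Z/2$ with probability at least $1/2$. Gaussian concentration shows that $\norm{Z\xi}>d\norm Z_F$ with probability at most $e^{-(d-1)^2/2}$. So each triple $(i,t,j)$ fails with probability at most $2^{-g}+2ge^{-(d-1)^2/2}$. Since $d\ge g\ge CL$, a union bound completes the proof.
\end{proof}

For the rest of the section, we assume that the conclusions of Lemma~\ref{lem:probes} hold.

\begin{lemma}[Residual Guarantee]\label{lem:residual}
For every processed row $t$, we have $\norm{B_t}^2\le R$, $\norm{B_t}_F\le d$, and $\norm{S_t^j}_F\le\theta d$ for $1\le j\le J$.
\end{lemma}
\begin{proof}
By induction on $t$, we have $\norm{B_t}^2\le R+4\le d$, and so $\norm{B_t}_F\le d$. For $2\le s\le t$, the last test after row $s-1$ raised no alarm. The subspace has only grown since that test, so Lemma~\ref{lem:probes} gives $\norm{(I-P_s)Y_{j,s-1}}\le2\theta$. Since $b_s=(I-P_s)b_s$, \eqref{eq:row} shows that row $s$ of $S_t^j$ has norm at most $2\theta\norm{b_s}/\rho$. The first row is zero. Therefore
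\[
\norm{S_t^j}_F\le2\theta\norm{B_t}_F/\rho\le\theta d=d^9\le2^J,
\]
and Lemma~\ref{lem:power} gives $\norm{B_t}^2\le R$.
\end{proof}

\subsection{Bounding the Dimension}
Fix a moment at which the algorithm has finished a row or has halted. Let $A,B,N,S$ be the matrices for all rows processed so far, and let $r=\dim W$. We first charge the alarms to large singular values of $N$.

\begin{lemma}[Bound on the Number of Alarms]\label{lem:alarms}
If $N$ has $h$ singular values larger than $\rho$, then there have been at most $2J^2h$ alarms.
\end{lemma}
\begin{proof}
There is no alarm at level $1$, since a tested probe has $\norm{y_1}\le d^2<\theta$. Fix a level $j\ge2$, and suppose that there were $m$ alarms at this level. Let the columns of $Z\in\RR^{d\times m}$ be the vectors $y_j$ that caused them, in order. Each column has distance more than $\theta$ from a subspace containing the earlier columns. Hence $m\le d$, and the product of the singular values of $Z$ is at least $\theta^m$. By Lemmas~\ref{lem:probes} and~\ref{lem:residual}, each column has norm at most $d\cdot\sqrt d\cdot\theta d$, so $\norm Z\le\theta d^4$.

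Consider one of these alarms, raised after row $t$. Let $\xi$ consist of the first $t$ inputs of its probe, followed by zeros. A probe driven by $\xi$ never changes after row $t$, because all its vectors lie in $W$ and all later residuals are orthogonal to them. The corresponding column of $Z$ is therefore $B^\top S^{j-1}\xi$. For the same reason $N\xi$ vanishes after coordinate $t$, so
\[
\norm{S\xi}\le d\norm{N_t}_F\le d\norm{B_t}\norm{B_t}_F\le d^{5/2}.
\]
Collecting the vectors $S\xi$ as the columns of $X$, we obtain $Z=B^\top S^{j-2}X$ with $\norm X\le d^3$.

Now $S$ is the sum of a matrix $S_0$ with $\norm{S_0}\le1$ and a matrix of rank at most $h$. By telescoping, $S^{j-2}-S_0^{j-2}$ has rank at most $Jh$. Thus all but $Jh$ singular values of $Z$ are at most $\norm B\norm X\le d^4$. If $m\ge Jh$, then
\[
d^{8m}=\theta^m\le(\theta d^4)^{Jh}(d^4)^{m-Jh}=d^{8Jh+4m},
\]
so $m\le2Jh$. Summing over the levels proves the claim.
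\end{proof}

Suppose now that $\sigma_{k+1}(A)\le1$. Let the columns of $V\in\RR^{d\times k}$ be the top $k$ right singular vectors of $A$. Write $a_t=Vx_t+e_t$ with $x_t=V^\top a_t$, so that the matrix $E$ with rows $e_t$ has $\norm E\le1$. Define
\[
G_t=I_k+\sum_{s\le t}x_sx_s^\top,\qquad\tau_t=x_t^\top G_t^{-1}x_t.
\]
The $\tau_t$ are the online ridge leverage scores of the vectors $x_t$, in the version that includes the current row. We bound their sum by the determinant argument of~\cite{CMP16,BDM20}, and we show that they pay for everything that $W$ misses of the head of $A$.

\begin{lemma}[Charging to Online Ridge Leverage Scores]\label{lem:scores}
Suppose that $\sigma_{k+1}(A)\le1$, and let $F$ have rows $(I-P_t)Vx_t$. Then $\norm F_F^2=O(RkL)$, and there have been $O(RkL)$ heavy rows.
\end{lemma}
\begin{proof}
The matrix determinant lemma gives $\det G_{t-1}=(1-\tau_t)\det G_t$. Hence
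\[
\sum_t\tau_t\le\sum_t\ln\frac{\det G_t}{\det G_{t-1}}\le k\ln(1+n/\gamma^2)=O(kL).
\]
Let $P$ be any orthogonal projection whose range contains those of $P_1,\ldots,P_t$. Then $A_t(I-P)=B_t(I-P)$ has norm at most $\sqrt R$. Subtracting the tail, the matrix with rows $(I-P)Vx_s$ for $s\le t$ has norm at most $\sqrt R+1$. It follows that
\begin{equation}\label{eq:head}
\norm{(I-P)VG_t^{1/2}}^2\le1+(\sqrt R+1)^2\le3R.
\end{equation}
With $P=P_t$, this gives $\norm{(I-P_t)Vx_t}^2\le3R\tau_t$, which proves the first claim.

If row $t$ is heavy, let $P$ be the projection just before it is added. Since $\norm{e_t}\le1$, we have $\norm{(I-P)Vx_t}>1$. Applying \eqref{eq:head} at time $t-1$ gives
\[
1<3R\,x_t^\top G_{t-1}^{-1}x_t=3R\,\frac{\tau_t}{1-\tau_t}.
\]
So every heavy row has $\tau_t>1/(3R+1)$, which proves the second claim.
\end{proof}

\begin{lemma}[Bound on the Dimension]\label{lem:dim}
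If $\sigma_{k+1}(A)\le1$, then $r=O(kLJ^5)$, with an implied constant independent of $C$.
\end{lemma}
\begin{proof}
Let $H$ have rows $P_te_t$, and let $E'=E-H$, so that $B=F+E'$. For $s<t$ we have $(I-P_t)(I-P_s)=I-P_t$, and hence $\tri(E'E'^\top)=\tri(E'E^\top)$. Expanding $BB^\top$ gives
\[
N=\underbrace{\tri(EE^\top)}_{N^{(1)}}-\underbrace{\tri(HE^\top)}_{N^{(2)}}+\underbrace{\tri(FB^\top+E'F^\top)}_{N^{(3)}}.
\]
We count the singular values larger than $\rho/3=16C_0^2J$ in each term. By \eqref{eq:tri}, $N^{(1)}$ has none.

Let $Q\in\RR^{d\times r}$ hold the orthonormal basis of $W$ in order of insertion. Then $H=T(EQ)Q^\top$ for a staircase truncation $T$. Since $\norm{EQ}_4\le r^{1/4}$, two applications of Theorem~\ref{thm:tri} give
\[
\norm{N^{(2)}}_4\le4C_0\norm H_4\le16C_0^2r^{1/4}.
\]
So $N^{(2)}$ has at most $r/J^4$ singular values larger than $\rho/3$.

By \eqref{eq:tri}, we also have $\norm{E'}\le1+\norm H\le\rho$, and $\norm B\le\sqrt R\le\rho$. Thus $\norm{N^{(3)}}_F\le2\rho\norm F_F$, and $N^{(3)}$ has at most $36\norm F_F^2$ singular values larger than $\rho/3$.

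By Weyl's inequality and Lemma~\ref{lem:scores}, $N$ has $h\le r/J^4+O(RkL)$ singular values larger than $\rho$. A heavy row adds one dimension, and an alarm adds at most $J$. Lemmas~\ref{lem:alarms} and~\ref{lem:scores} therefore give
\[
r\le O(RkL)+2J^3h\le\frac{2r}J+O(J^3RkL).
\]
Since $J\ge4$ and $R=O(J^2)$, the claim follows.
\end{proof}

We now undo the scaling and state the full guarantee.

\begin{theorem}[Online Approximation at a Fixed Scale]\label{thm:online}
Given $\Delta\ge\gamma$, there is an online algorithm that outputs rows $\hat a_t$ in a growing subspace of dimension at most $r_{\max}+J=\tO(k)$, until it reports overflow. It uses $\tO(dk)$ words and $\tO(dk)$ time per row. With high probability:
\begin{enumerate}
\item For every processed row $t$, the matrix $\hat A_t$ of outputs has $\lVert A_t-\hat A_t\rVert\le\sqrt R\,\Delta=O(\log d)\,\Delta$.
\item If it overflows at row $t$, then $\sigma_{k+1}(A_t)>\Delta$.
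\end{enumerate}
\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg:online} on the rows $a_t/\Delta$, and multiply its outputs by $\Delta$. The first claim is Lemma~\ref{lem:residual}. The second follows from Lemma~\ref{lem:dim} for sufficiently large $C$.

The probes consist of $(r_{\max}+1)gJ=\tO(k)$ vectors, and each is updated in $O(d)$ time. To perform all the tests within the same time bound, we store $(I-P_W)y_j$ in place of $y_j$. This changes neither $\ip{b_t}{y_j}$ nor the subspace after an alarm, and a test then takes $\tO(d)$ time. Each new basis vector is projected out of all stored vectors in $\tO(dk)$ time. At most $\min(t,r_{\max}+J)$ basis vectors are created in the first $t$ rows, since $W$ lies in the span of these rows. The time per row is thus $\tO(dk)$, amortized over the stream.
\end{proof}

\section{Algorithms in the Streaming and Sliding Window Models}\label{sec:models}
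In this section, we remove the need to know $\Delta$. The \emph{scales} are the values $\gamma,2\gamma,4\gamma,\ldots$, up to the first that is at least $\sqrt n$. There are $O(L)$ of them, and one always lies in $[\bar\sigma,2\bar\sigma]$.

\subsection{One-Pass Low-Rank Approximation}
\begin{theorem}[One-Pass Spectral-Norm Low-Rank Approximation]\label{thm:stream}
There is a one-pass algorithm with $\tO(dk)$ words of space and $\tO(dk)$ amortized time per row that, with high probability, outputs a rank $k$ orthogonal projection $P$ and numbers $s_1,\ldots,s_d$ such that
\[
\norm{A-AP}\le O(\log d)\,\bar\sigma\qquad\text{and}\qquad\sigma_i\le s_i\le\sigma_i+O(\log d)\,\bar\sigma\quad\text{for all }i.
\]
\end{theorem}
\begin{proof}
Run the algorithm of Theorem~\ref{thm:online} at every scale. For each run, maintain $\hat A^\top\hat A$ in the basis of its subspace, which takes $\tO(k^2)$ words and time per row. At the end, take the smallest scale $\Delta$ that has not overflowed. Adding rows cannot decrease $\sigma_{k+1}$, so no scale that is at least $\bar\sigma$ overflows. Hence $\Delta\le2\bar\sigma$.

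Let $P$ project onto the top $k$ right singular vectors of $\hat A$, and let $s_i=\sigma_i(\hat A)+\sqrt R\Delta$. Then
\[
\norm{A-AP}\le\lVert A-\hat A\rVert+\sigma_{k+1}(\hat A)\le\sigma_{k+1}+2\sqrt R\Delta,
\]
and Weyl's inequality gives $\sigma_i\le s_i\le\sigma_i+2\sqrt R\Delta$.
\end{proof}

\subsection{Sliding Window Low-Rank Approximation}
The online algorithm never revises an output, so its error bound holds for every subset of the rows. It remains to track the suffixes of the outputs. These lie in dimension $\tO(k)$, where we can afford the reverse online sampling algorithm of Braverman et al.

\begin{theorem}[Spectral Approximation of All Suffixes]\cite[Section 2.1]{BDM20}\label{thm:bdm}
Consider a stream of at most $n$ rows in $\RR^r$, where $r\le d$, in which every matrix of consecutive rows has condition number at most $\kappa\ge2$. There is an algorithm that, with high probability, stores $O(r\log(nd)\log\kappa)$ rescaled rows and yields, for every suffix $Z$ of the stream, a matrix $M$ with $\frac12Z^\top Z\preceq M^\top M\preceq\frac32Z^\top Z$.
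\end{theorem}

\begin{theorem}[Sliding Window Spectral-Norm Low-Rank Approximation]\label{thm:window}
There is an algorithm that, with high probability, uses $\tO(dk)$ words and has the following guarantee. Given the length of any suffix $A$ of the rows seen so far, it outputs a rank $k$ orthogonal projection $P$ with $\norm{A-AP}\le O(\log d)\max(\sigma_{k+1}(A),\gamma)$.
\end{theorem}
\begin{proof}
At each scale, run the algorithm of Theorem~\ref{thm:online}. When a run overflows, call it \emph{complete}, and start an independent run with the next row. We keep the current run and the last complete one. By a union bound, all runs satisfy Theorem~\ref{thm:online}.

Let $r=\min(d,r_{\max}+J)$. Each run writes its outputs in the basis of its subspace, pads them with zeros to dimension $r$, and adds independent Gaussian noise of standard deviation $\eta=\gamma/(Cnd)^2$ to each coordinate. It feeds the resulting rows to its own copy of the algorithm of Theorem~\ref{thm:bdm}. With high probability, the noise matrix of each run has norm at most $\gamma$.

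The noise serves only to bound the condition number. With high probability, in every block of at most $r$ consecutive rows, each row has distance at least $\eta/(nd)^{O(1)}$ from the span of the others. The smallest singular value of such a block is then at least $\eta/(nd)^{O(1)}$. Every longer block contains a block of exactly $r$ rows, so it obeys the same bound. Thus $\log\kappa=O(L)$, and the total space is $\tO(dk)$.

Given a window $A$, take the smallest scale $\Delta$ whose kept runs cover it. If a scale is at least $\sigma_{k+1}(A)$, then by Theorem~\ref{thm:online} none of its complete runs lies inside the window, so its kept runs do cover the window. Hence $\Delta\le2\bar\sigma$.

The window consists of a suffix of each of at most two runs. Map their noisy rows back to $\RR^d$ using the stored bases, discarding unused coordinates, and call the result $\tilde A$. Then $\lVert A-\tilde A\rVert\le2\sqrt R\Delta+2\gamma$. Mapping back and stacking the matrices from Theorem~\ref{thm:bdm} gives $M$ with $\frac12\tilde A^\top\tilde A\preceq M^\top M\preceq\frac32\tilde A^\top\tilde A$. Let $P$ project onto the top $k$ right singular vectors of $M$. Then
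\[
\lVert\tilde A-\tilde AP\rVert\le\sqrt2\,\sigma_{k+1}(M)\le\sqrt3\,\sigma_{k+1}(\tilde A).
\]
It follows that $\norm{A-AP}\le\sqrt3\,\sigma_{k+1}(A)+(1+\sqrt3)\lVert A-\tilde A\rVert=O(\log d)\,\bar\sigma$.
\end{proof}

\section{Lower Bounds for One or More Passes}\label{sec:lower}
In this section, we show that the approximation factor must grow with $d$ unless the space is nearly quadratic or the number of passes is logarithmic. We write $\mathsf H$ for entropy and $\mathsf I$ for mutual information, both in nats. We need the following inequality of Busemann and Straus~\cite{BS60} and Grinberg~\cite{Gri91}, in Gardner's form for Borel sets.

\begin{theorem}[Volumes of Random Sections]\cite{Gar07}\label{thm:sections}
Let $K\subset\RR^d$ be a bounded Borel set, let $1\le m<d$, and let $U$ be a uniformly random $m$-dimensional subspace. If $\omega_j$ is the volume of the unit ball in $\RR^j$, then
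\[
\EE_U\left(\frac{\operatorname{vol}_m(K\cap U)}{\omega_m}\right)^d\le\left(\frac{\operatorname{vol}_d(K)}{\omega_d}\right)^m.
\]
\end{theorem}

We first convert it into a statement about information.

\begin{lemma}[Information about a Vector in a Subspace]\label{lem:info}
Let $U$ be a uniformly random $m$-dimensional subspace, and let $v$ be a uniformly random unit vector in $U$. For every random variable $\Pi$ with finitely many values,
\[
\frac md\,\mathsf I(v;\Pi)\le\mathsf I(v;\Pi\mid U)+\frac1d\,\mathsf I(U;\Pi).
\]
\end{lemma}
\begin{proof}
Fix a value $\pi$ of positive probability. Let $f_\pi$ be the density of $v$ given $\Pi=\pi$, with respect to the uniform distribution on the sphere. It is bounded and has mean $1$. Let $\phi_\pi(U)$ be the average of $f_\pi^{m/d}$ over the unit sphere of $U$. Apply Theorem~\ref{thm:sections} to the star-shaped set with radial function $f_\pi^{1/d}$. In polar coordinates, it states that $\EE_U\,\phi_\pi(U)^d\le1$.

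We use the variational inequality $\EE_\mu\psi\le\mathrm{KL}(\mu\|\nu)+\ln\EE_\nu e^\psi$ twice. First let $\mu$ be the law of $v$ given $(U,\Pi)$, let $\nu$ be its law given $U$, and take $\psi=\frac md\ln f_\Pi$. Averaging gives
\[
\frac md\,\mathsf I(v;\Pi)\le\mathsf I(v;\Pi\mid U)+\EE\ln\phi_\Pi(U).
\]
Next let $\mu$ be the law of $U$ given $\Pi$, let $\nu$ be uniform, and take $\psi=d\ln\phi_\Pi$. Averaging gives $d\,\EE\ln\phi_\Pi(U)\le\mathsf I(U;\Pi)$.
\end{proof}

Our hard distribution has $2\le p\le d/2$ players. Let $m=\lfloor d/p\rfloor$, so that $d/m\le2p$. Draw a uniformly random unit vector $v$. Given $v$, draw independent uniformly random $(m-1)$-dimensional subspaces $U_1',\ldots,U_p'$ of $v^\perp$. Player $i$ receives only $U_i=\operatorname{span}(v)\oplus U_i'$. By rotation invariance, each pair $(U_i,v)$ is distributed as in Lemma~\ref{lem:info}.

\begin{lemma}[Growth of Information]\label{lem:growth}
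Suppose that the players follow a deterministic protocol in which they write $T$ messages of $s$ bits on a blackboard, speaking in a fixed order. Then the transcript $\Pi$ has $\mathsf I(v;\Pi)\le2(2p)^T\,Ts/d$.
\end{lemma}
\begin{proof}
Let $\Pi_j=(M_1,\ldots,M_j)$ be the first $j$ messages, and let $I_j=\mathsf I(v;\Pi_j)$. The inputs consistent with a transcript form a product set. So $U_1,\ldots,U_p$ remain independent given $v$ and any $\Pi_j$.

Let player $i$ write $M_j$, and consider $\ell\le j$. If player $i$ also writes $M_\ell$, then $\mathsf I(v;M_\ell\mid\Pi_{\ell-1},U_i)=0$. Otherwise $M_\ell$ is independent of $U_i$ given $(v,\Pi_{\ell-1})$, so
\[
\mathsf I(v;M_\ell\mid\Pi_{\ell-1},U_i)=\mathsf H(M_\ell\mid\Pi_{\ell-1},U_i)-\mathsf H(M_\ell\mid\Pi_{\ell-1},v)\le\mathsf I(v;M_\ell\mid\Pi_{\ell-1}).
\]
The term $\ell=j$ is of the first kind, so the chain rule gives $\mathsf I(v;\Pi_j\mid U_i)\le I_{j-1}$. Also $\mathsf I(U_i;\Pi_j)\le Ts$. Lemma~\ref{lem:info} now yields $I_j\le2p\,(I_{j-1}+Ts/d)$. The claim follows from $I_0=0$.
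\end{proof}

\begin{theorem}[Space, Passes, and Approximation]\label{thm:lower}
Let $\alpha\ge1$, let $q\ge1$, and let $d$ be sufficiently large. Consider streams of at most $d$ rows of norm at most $1$, whose entries are multiples of $d^{-2}$. Suppose that a randomized $q$-pass algorithm outputs a unit vector $u$, and that it solves one of the following two problems with probability at least $2/3$ on every such stream.
\begin{enumerate}
\item Achieve $\norm{A-Auu^\top}\le\alpha\max(\sigma_2,1)$.
\item If $\sigma_1\ge\alpha\sigma_2$, achieve $\ip u{v_1}^2\ge1/2$ for a top right singular vector $v_1$.
\end{enumerate}
Then it uses at least $d^2\exp(-O(q\alpha^2\log2\alpha))$ bits of memory.
\end{theorem}
\begin{proof}
Let $p=\lceil10^4\alpha^2\rceil$. We may assume that $p\le d/2$, since otherwise the claimed bound is less than one bit. Player $i$ picks an orthonormal basis of $U_i$ as a function of $U_i$ alone. Let $A^\circ$ have all these vectors as rows, ordered by player. The stream $A$ is obtained by rounding each entry toward zero to a multiple of $d^{-2}$, so $\norm{A-A^\circ}\le1$. We have
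\[
A^{\circ\top}A^\circ=p\,vv^\top+\sum_{i=1}^pP_{U_i'}.
\]

To bound the sum, which vanishes if $m=1$, realize $U_i'$ as the column span of a standard Gaussian matrix $\Gamma_i\in\RR^{(d-1)\times(m-1)}$. Let $\Gamma=[\Gamma_1\cdots\Gamma_p]$. By the standard bounds on extreme singular values~\cite{DS01}, with probability $1-e^{-\Omega(d)}$ we have $\norm\Gamma\le3\sqrt d$ and $\sigma_{\min}(\Gamma_i)\ge\sqrt d/2$ for all $i$. In that case $\sum_iP_{U_i'}\preceq\frac4d\Gamma\Gamma^\top\preceq36I$, and hence
\[
\sigma_2(A)\le\norm{A-Avv^\top}\le7,\qquad\sigma_1(A)\ge\sqrt p-1\ge99\alpha.
\]

A correct output then has $\ip uv^2\ge1/4$. For the first problem, this follows from
\[
p\,(1-\ip uv^2)\le\norm{A^\circ-A^\circ uu^\top}^2\le(7\alpha+1)^2\le64\alpha^2.
\]
For the second, the promise holds, and \eqref{eq:angle} shows that the angle between the lines through $v$ and $v_1$ has sine at most $7/99$. The angle between the lines through $u$ and $v$ is thus less than $60^\circ$.

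Fix the coins of the algorithm so that $\ip uv^2\ge1/4$ with probability at least $1/2$ over the input. If it uses $s$ bits, the players can simulate it with $T=pq$ messages of $s$ bits, and the transcript $\Pi$ determines $u$. For any fixed $u$, a uniformly random $v$ has $\ip uv^2\ge1/4$ with probability at most $2e^{-d/8}$. The data processing inequality therefore gives
\[
\mathsf I(v;\Pi)\ge\frac12\Big(\frac d8-\ln2\Big)-\ln2\ge\frac d{20}.
\]
By Lemma~\ref{lem:growth}, $s\ge d^2/\big(40\,T(2p)^T\big)=d^2\exp(-O(q\alpha^2\log2\alpha))$.
\end{proof}

\end{document}
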